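\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{discussion}[theorem]{Discussion}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bV}{\mathbf V}
\newcommand{\bn}{\mathbf n}
\newcommand{\bc}{\mathbf c}
\newcommand{\cO}{\mathcal O}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gu}{\mathfrak u}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\rest}{{\restriction}}
\newcommand{\cat}{{}^\frown}

\begin{document}

\title{Small characters and the near-coherence classes of $\beta(\bbN)$}
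\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite $\bn\ge 2$ it is consistent that there are exactly $\bn$ near-coherence classes of ultrafilters on $\bbN$; equivalently, that the Stone--\v Cech remainder of the half-line has exactly $\bn$ composants. In the same models $\gd$ is as large as we like, and every regular uncountable cardinal below it is the character of an ultrafilter.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The character spectrum $\Sp_\chi$ is the set of cardinals which occur as the least size of a base of an ultrafilter on $\bbN$; the definitions are collected in \ref{z1} below. Brendle and Shelah \cite{BnSh} showed that it can be large. Shelah \cite{Sh846}, \cite{Sh915} showed, starting from measurable cardinals, that it can have many prescribed gaps. The forcing of \cite{Sh915} adds dominating reals cofinally often, so all the characters it produces are at least $\gd$. Whether there can be many characters below $\gd$ was left open in \cite{BnSh}.

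This lower part of the spectrum is tied to the global structure of $\beta(\bbN)$. The ultrafilters of character $<\gd$ all lie in one near-coherence class (Blass \cite{Bl86}). If there are none, then there are $2^{\gc}$ classes, and in any case the number of classes is finite or $2^{\gc}$ (Banakh and Blass \cite{BaBl}). This number is also the number of composants of the continuum $\beta[0,\infty)\setminus[0,\infty)$ (Mioduszewski \cite{Mio}, see \cite{Bl87}).

Which finite numbers can occur? For this problem see \cite{BaBl} and \cite{Mi07}. Blass and Shelah \cite{BsSh} proved that there may be just one class. Two and three classes were obtained by Mildenberger \cite{Mi24}, see also \cite{BrMi}, in models of $\gc=\aleph_2$. As far as we know, every case from four on has been open. The number of Q-points up to isomorphism can be any finite number \cite{HHO}, see also \cite{HoOz}, but this puts no upper bound on the number of classes. Here we show that all the remaining values occur, and answer the question of Brendle and Shelah in the same model.

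\begin{main}
Assume CH. Let $2\le\bn<\omega$, let $\kappa\ge\aleph_2$ be regular and let $\lambda=\lambda^{\aleph_0}\ge\kappa$. Some proper $\aleph_2$-c.c.\ forcing notion of cardinality $\lambda$ forces:
\begin{enumerate}
\item[(a)] there are exactly $\bn$ near-coherence classes of ultrafilters;
\item[(b)] one class contains an ultrafilter of character $\aleph_1$, and each of the others contains a Ramsey ultrafilter of character $\kappa$;
\item[(c)] $\gu=\aleph_1$, $\gd=\kappa$ and $\gc=\lambda$;
\item[(d)] every regular uncountable $\theta\le\lambda$ is the character of a P-point.
\end{enumerate}
\end{main}

So the dichotomy of Banakh and Blass is the only restriction on the number of classes.

Here is the idea. We do not iterate. A condition deals with countably many generic sets $x_j\subseteq\bbN$ at once, the indices $j$ being ordinals. It cuts $\bbN$ into intervals. On each interval the generic chooses a ``letter'' $c$, and only the sets $x_j$ with $j<c$ grow there. What is added to $x_j$ depends only on the past of $j$ itself, and this gives the chain condition. A partition theorem for words shows that P-points of the ground model are preserved, which provides one class.

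Each interval also carries $\bn-1$ marked points, and a stronger condition must choose its marks among the old ones. Each kind of mark generates a Ramsey ultrafilter, which provides another class. Finally, an ultrafilter outside the first class has to stay close to every $x_k$. By a $\Delta$-system argument, some $x_k$ can be confined to the vicinity of the marks, so there are no further classes.

With one coordinate and no marks the forcing is essentially that of Matet \cite{Ma}, see \cite{Bl89}. The partition theorem is proved by the Galvin--Glazer method, with a chain of idempotents as in \cite{Go} and \cite{BBH}. The last step in the preservation of P-points is the interval argument of \cite{Mil} and \cite{BsSh}. Playing two copies of a condition against a name of an ultrafilter is in the spirit of \cite{ChGu}.

In \S1 we define the forcing and prove the partition theorem. In \S2 we prove properness and preservation of P-points. The characters are computed in \S3, and the classes are counted in \S4. As in \cite{Sh915}, $p\le q$ means that $q$ is the stronger condition.

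\begin{definition}\label{z1}
1) Unless said otherwise, an ultrafilter is a non-principal ultrafilter on $\bbN$. Its character $\chi(D)$ is the least size of a family $\mathcal B\subseteq D$ such that every member of $D$ almost includes a member of $\mathcal B$. The set of all characters is $\Sp_\chi$, and $\gu=\min\Sp_\chi$.

2) Let $f(D)=\{X:f^{-1}[X]\in D\}$. Ultrafilters $D,D'$ are \emph{nearly coherent} when $f(D)=f(D')$ for some finite-to-one $f:\bbN\to\bbN$. This is an equivalence relation \cite{Bl86}.

3) $D$ is a \emph{P-point} when any countably many of its members have a pseudo-intersection in $D$. It is a \emph{Q-point} when every finite-to-one function is one-to-one on a member of $D$. It is \emph{Ramsey} when it is both.
\end{definition}

\section{Preliminaries}

We introduce words and conditions, describe the simple ways of extending a condition, and then prove the partition theorem. For the whole paper we assume

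\begin{hypothesis}\label{a1}
CH holds, $\bn,\kappa,\lambda$ are as in the Theorem, and $\delta$ is the ordinal sum $\lambda+\kappa$. The symbol $\infty$ is above all ordinals. Unless said otherwise, $e$ varies over $\{1,\dots,\bn-1\}$.
\end{hypothesis}

\begin{definition}\label{a2}
1) A \emph{frame} is a pair $(A,\bar F)$, where $A\subseteq\delta$ is countable, $0\in A$, and $\bar F=\langle F_n:n<\omega\rangle$ is a $\subseteq$-increasing sequence of finite sets with $\{0,\infty\}\subseteq F_0$ and with union $A\cup\{\infty\}$. The members of $A$ are \emph{coordinates}, and those of $A\cup\{\infty\}$ are \emph{letters}.

2) A \emph{word} is a finite sequence $w$ of letters, and $|w|$ is its length. A coordinate $j$ is \emph{active} at the position $n$ when $j<w(n)$. Its \emph{history} $w^j\in{}^{|w|}2$ records the positions at which it is active. We write $w\wedge c$ for the letterwise minimum of $w$ and $c$, and $c^n$ for the constant word of length $n$.

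3) The set of letters which are \emph{free after} $w$ is
\[
L(w)=F_0\cup\bigcup_{n<|w|}\{a\in F_{n+1}:a<w(n)\}.
\]
We call $w$ \emph{legal} when $w(n)\in L(w\rest n)$ for all $n<|w|$. Let $T$ be the set of legal words.

4) For $w\in T$ and $j\in A$, the \emph{cell} of $j$ after $w$ is $A\cap[a,a')$, where $a\le j<a'$ and $a,a'$ are consecutive members of $L(w)$.
\end{definition}

\begin{observation}\label{a3}
1) $L(w)\subseteq F_{|w|}$ and $L(\infty^n)=F_n$. There are finitely many legal words of each length. Whether $j\in L(w)$ depends only on $j$ and $w^j$, and making $j$ active at more positions keeps it free.

2) Let $w\in T$, $j\in A$, and let $t$ be minimal such that $j$ is active at no position $\ge t$. The endpoints of the cell of $j$ are consecutive members of $F_t$. So the cell depends only on $j$ and $w^j$. All its members have the same history.

3) Let $(A,\bar F)$, $(A',\bar F')$ be frames with $A\subseteq A'$. Let $c^+$ be the least member of $A\cup\{\infty\}$ which is $\ge c$, and define $w^+$ letterwise. Members of $A$ have the same history in $w$ and $w^+$. Assume that $c\in F'_n$ implies $c^+\in F_n$, for all $n$. Then for $w\in T'$ we have $w^+\in T$, and $c\in L'(w)$ implies $c^+\in L(w^+)$.
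\end{observation}

\begin{proof}
1) By the definitions.

2) Let $a\le j<a'$ be consecutive in $F_t$. Both are in $L(w\rest t)$. This is clear if $t=0$. If $t>0$ then $j<w(t-1)\in F_t$, so $a'\le w(t-1)$, and $w(t-1)$ itself is free. As $L(w\rest t)\subseteq F_t$, it has no member in $(a,a')$. By induction on $n\ge t$ this remains true of $L(w\rest n)$: the letter $w(n)$ is free and $\le j$, hence $\le a$. The last sentence holds as every letter of $w$ is in $L(w)$.

3) Use induction on $|w|$. Suppose $c\in F'_{n+1}$ and $c<w(n)$. If $c^+<w(n)^+$ then $c^+\in L(w^+)$ by definition. Otherwise $c^+=w(n)^+$, which is free by the induction hypothesis.
\end{proof}

\begin{definition}\label{a4}
A condition $p\in\bbP$ consists of a frame $(A,\bar F)$, consecutive non-empty finite intervals $I_0<I_1<\cdots$ covering an end segment of $\bbN$, \emph{marks} $m_{n,e}\in I_n$, and finite sets $x_w(j)\subseteq\bbN$ for $w\in T$, $j\in A$, such that:
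\begin{enumerate}
\item[(a)] $x_w(j)$ depends only on $j$ and $w^j$;
\item[(b)] if $w\cat c\in T$ then $x_w(j)\subseteq x_{w\cat c}(j)\subseteq x_w(j)\cup I_{|w|}$, and $x_{w\cat c}(j)=x_w(j)$ when $c\le j$;
\item[(c)] for $j\in F_n\cap A$ there is a set $b_n(j)$ such that $x_{w\cat c}(j)\setminus x_w(j)=b_n(j)$ whenever $w\cat c\in T$, $|w|=n$, $j\in L(w)$ and $j<c$;
\item[(d)] $m_{n,e}\in b_n(j)$ for all $e$ and all $j\in F_n\cap A$; in particular $b_n(j)\neq\emptyset$.
\end{enumerate}
Let $M_e=\{m_{n,e}:n<\omega\}$ and $M=\bigcup_eM_e$. We write $A_p$, $T_p$, $L_p$, $F^p_n$, $M^p_e$ and so on.
\end{definition}

For example, take $A=\{0\}$, $I_n=\{n\}$ and $x_w(0)=\{n:w(n)=\infty\}$.

\begin{definition}\label{a5}
1) Let $p\le q$ when $A_p\subseteq A_q$ and there are a map $\pi:T_q\to T_p$, called a \emph{witness}, and numbers $\ell_0<\ell_1<\cdots$ such that:
\begin{enumerate}
\item[(a)] $I^q_n=\bigcup\{I^p_t:\ell_n\le t<\ell_{n+1}\}$, and $M^q_e\subseteq M^p_e$ for each $e$;
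\item[(b)] $|\pi(w)|=\ell_{|w|}$, and $\pi$ preserves being an initial segment;
\item[(c)] $x^q_w(j)=x^p_{\pi(w)}(j)$ for $j\in A_p$;
\item[(d)] $L_q(w)\cap A_p\subseteq L_p(\pi(w))$.
\end{enumerate}

2) Let $p\le_nq$ when, moreover, $F^q_i=F^p_i$ for $i\le n$ and some witness is the identity on words of length $\le n$. If $p\le_0q$ we call $q$ a \emph{pure} extension.

3) For $u\in T_p$ of length $n$, let $p^u$ be the condition with the same coordinates, with the sequence $\langle L_p(u),F_{n+1},F_{n+2},\dots\rangle$, with the intervals and marks of $p$ from the $n$-th on, and with the sets $x_{u\cat w}(j)$.
\end{definition}

\begin{observation}\label{a6}
1) The relations $\le$ and $\le_n$ are quasi orders, and $p\le p^u$. If $\pi$ witnesses $p\le q$ then $p^{\pi(w)}\le q^w$.

2) Let $\pi$ witness $p\le q$, let $w\cat c\in T_q$, $|w|=n$ and $j\in L_q(w)\cap A_p$. Put
\[
S=\{t\in[\ell_n,\ell_{n+1}):b^q_n(j)\cap I^p_t\ne\emptyset\}.
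\]
Then $b^q_n(j)=\bigcup_{t\in S}b^p_t(j)$. In $\pi(w\cat c)$, the coordinate $j$ is active at $t\in[\ell_n,\ell_{n+1})$ iff $j<c$ and $t\in S$.
\end{observation}

\begin{proof}
1) Compose, or shift, the witnesses.

2) By \ref{a5}(1)(d), $j$ is free after $\pi(w)$. So $x^q_{w\cat c}(j)\setminus x^q_w(j)$ is the union of the non-empty sets $b^p_t(j)\subseteq I^p_t$ over those $t\in[\ell_n,\ell_{n+1})$ at which $j$ is active. This difference is $b^q_n(j)$ if $j<c$, for instance if $c=\infty$, and is empty otherwise.
\end{proof}

\begin{claim}[Condensation]\label{a7}
1) Let $p\in\bbP$ and $0=\ell_0<\ell_1<\cdots$. Assume:
\begin{enumerate}
\item[(a)] $v_n\in T_p$ has length $\ell_{n+1}$, is $0$ below $\ell_n$, and contains $\infty$;
\item[(b)] $(A_p,\bar F')$ is a frame with $F'_0\subseteq F^p_0$ and $F'_{n+1}\subseteq L_p(v_n)$;
\item[(c)] $t(n,e)$ is a position at which $v_n$ is $\infty$.
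\end{enumerate}
Then there is $q$ with this frame and with the marks $m^p_{t(n,e),e}$ such that $p\le q$ is witnessed by
\[
\pi(w)(t)=\min\{v_n(t),w(n)\}\qquad(\ell_n\le t<\ell_{n+1},\ n<|w|).
\]
We call $q$ a \emph{condensation} of $p$ by $\langle v_n:n<\omega\rangle$. The choice $\bar F'=\bar F^p$ is always allowed, gives $p\le_0q$, and is meant unless we say otherwise.

2) Replacing $F^p_0$ by a subset containing $0,\infty$ gives an extension of $p$.

3) For every $n$ and finite $F\subseteq A_p$ there is $q$ with $p\le_nq$ and $F\subseteq F^q_{n+1}$.
\end{claim}

\begin{proof}
1) We show by induction on $n=|w|$ that $\pi(w)$ is legal and $L'(w)\subseteq L_p(\pi(w))$. Let $c\in L'(w)$. A new letter of $\pi(w\cat c)$ is either $c$, which is free, or a letter $a<c$ of $v_n$. Every coordinate $a<c$ is active in $\pi(w\cat c)$ wherever it is active in $v_n$. So \ref{a3}(1), the legality of $v_n$ and clause (b) give both assertions.

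Let $x^q_w(j)=x^p_{\pi(w)}(j)$. The history $\pi(w)^j$ depends only on $j,w^j$, and \ref{a4}(c),(d) hold with $b^q_n(j)=\bigcup\{b^p_t(j):j<v_n(t)\}$. Lastly $F^p_{n+1}\subseteq L_p(v_n)$, as $v_n$ has $\infty$ at a position $\ge n$.

2), 3) Let $v_i$ have $\infty$ at its last position and $0$ elsewhere. For (2) use $\ell_i=i$. For (3) use $\ell_i=i$ for $i\le n$, $\ell_i=i+l$ for $i>n$ with $l$ large, and $F'_i=F^p_{\ell_i}$.
\end{proof}

\begin{definition}\label{a8}
Conditions $p_1,p_2$ are \emph{parallel} when they have the same intervals and marks, and $x^{p_1}_w(j)=x^{p_2}_w(j)$ for all $j\in A_{p_1}\cap A_{p_2}$ and all words $w$ in the letters $0,\infty$.
\end{definition}

\begin{claim}\label{a9}
1) If $j\in\delta\setminus A_p$ then $p$ has a pure extension with coordinates $A_p\cup\{j\}$ and witness $w\mapsto w^+$. For every finite $F\subseteq\delta$, the conditions with $F\subseteq F_0$ are dense.

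2) Parallel conditions have a common extension with the same intervals and marks.

3) Among any $\aleph_2$ conditions, $\aleph_2$ are pairwise parallel. So $\bbP$ satisfies the $\aleph_2$-c.c. Also $|\bbP|=\lambda$.
\end{claim}

\begin{proof}
1) Add $j$ to those $F_n$ for which $n\ge1$ and $j^+\in F_n$. Use $x^p_{w^+}(i)$ for $i\in A_p$, and let $x_w(j)=\bigcup\{I_n:j<w(n)\}$. This works by \ref{a3}(3). For the second sentence, add the members of $F$ to get $q$, and pass to $q^{\infty^l}$ with $l$ large.

2) Let $A=A_{p_1}\cup A_{p_2}$, and let $c^{+l}$ be $c^+$ computed for $A_{p_l}$. Put
\[
F_n=\{c\in F^{p_1}_n\cup F^{p_2}_n:c^{+1}\in F^{p_1}_n\text{ and }c^{+2}\in F^{p_2}_n\}.
\]
This is a frame. For $j\in A_{p_l}$ let $x_w(j)=x^{p_l}_{w^{+l}}(j)$. The two definitions agree on common coordinates by \ref{a4}(a), since every history comes from a word in $0,\infty$. Now apply \ref{a3}(3).

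3) By CH we may assume that the sets of coordinates form a $\Delta$-system. There are only $\aleph_1$ possibilities for the intervals, the marks, and the sets $x_w(j)$ with $j$ in the root and $w$ in $0,\infty$. Finally $|\bbP|=|\delta|^{\aleph_0}=\lambda$.
\end{proof}

Below, $G\subseteq\bbP$ is generic over $\bV$, and $x_j=\bigcup\{x^p_\emptyset(j):p\in G,\ j\in A_p\}$. By \ref{a9}(1) and \ref{a4}(d), each $x_j$ is infinite. A \emph{play} of $p\in G$ is an infinite sequence $g$ of letters such that $g\rest n\in T_p$ and $p^{g\rest n}\in G$ for all $n$. A witness for $p\le q$ maps plays of $q$ to plays of $p$.

\begin{observation}\label{a10}
1) If $p^u\in G$ then $p$ has a play extending $u$.

2) Let $g$ be a play of $p$ and $j\in A_p$. Then $x_j=\bigcup_nx^p_{g\rest n}(j)$. For all large $n$, the set $x_j\cap I_n$ is $b_n(j)$ if $j<g(n)$ and is empty otherwise.

3) If $p\in G$ and $i<j$ are in $A_p$ then $M^p\cap x_j\subseteq^*x_i$.

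4) If $A_p$ has a last element then every play of $p$ contains $\infty$ infinitely often.
\end{observation}

\begin{proof}
1) By \ref{a6}(1), if $p^u\le q$ then $q^{\langle0\rangle}$ extends some $p^{u\cat c}$.

2) The inclusion $\supseteq$ is clear. If $q$ extends $p^{g\rest n}$, then $x^q_\emptyset(j)$ and $x^p_{g\rest n}(j)$ agree below $\min I_n$, which gives the converse. As $x_j$ is infinite, $j$ is active infinitely often, so it is eventually free. Now use \ref{a4}(b),(c).

3), 4) follow from (2).
\end{proof}

We turn to the partition theorem. Fix a frame. Let $W$ be the set of functions from $\omega$ to $A\cup\{\infty\}$ which are eventually $0$, and identify a word with its extension by zeros. Under the pointwise maximum $\vee$, the set $W$ is a semigroup. Let $\rec(w)$, the set of \emph{records} of $w$, consist of the non-zero letters $w(n)$ which exceed all earlier letters. A letter can become free only through a larger one, so
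\begin{enumerate}
\item[$\boxplus$] if $u\cat w$ is legal then $\rec(w)\subseteq L(u)$.
\end{enumerate}

\begin{claim}\label{a11}
Let $p\in\bbP$ and let $\bc$ be a colouring of $W\times W$ by finitely many colours. There are $\ell_n,v_n$ as in \ref{a7}(1)(a) such that, for $w\in T_p$ and $\pi$ as there, the colour $\bc(\pi(w),v_{|w|})$ depends only on $\rec(w)$. Once $v_n\in W$ is chosen, $\ell_{n+1}$ may be taken as large as we wish.
\end{claim}

\begin{proof}
Let $\beta W$ be the space of all ultrafilters on $W$, with
\[
Z\in E+E'\iff\{z:\{z':z\vee z'\in Z\}\in E'\}\in E.
\]
We use the following standard facts, see \cite{HiSt}. The operation is associative, and $E\mapsto E+E'$ is continuous. Homomorphisms of $W$ extend to continuous homomorphisms of $\beta W$. Every non-empty closed subsemigroup contains an idempotent. Let $\tau_a$ be the extension of the homomorphism $z\mapsto z\wedge a$.

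Let $H_n$ be the set of legal words which contain $\infty$ and are $0$ below $n$. Let $H$ be the set of $E\in\beta W$ containing every $H_n$; it is closed and non-empty.
\begin{enumerate}
\item[$(*)_1$] $H+\tau_a[H]\subseteq H$ for every letter $a$. In particular $H$ is a semigroup.
\end{enumerate}
[Why? Let $a\in F_n$ and $v\in H_n$, so $a\in L(v)$. Let $v'\in H_l$ with $l$ beyond the support of $v$. Then $v\vee(v'\wedge a)$ is legal as in the proof of \ref{a7}, so it is in $H_n$.]
\begin{enumerate}
\item[$(*)_2$] There are $E_b\in\tau_b[H]$, for all letters $b$, such that $\tau_a(E_b)=E_a$ and $E_b+E_a=E_b$ whenever $a\le b$.
\end{enumerate}
[Why? Use induction on $b$. Let $E_0$ be principal at the zero function. For $a<b$ let
\[
K_a=\{E\in\tau_b[H]:\tau_a(E)=E_a\text{ and }E+E_a=E\}.
\]
By the induction hypothesis these are closed subsemigroups which decrease with $a$. They are non-empty: if $E'\in H$ and $\tau_a(E')=E_a$, then $\tau_b(E'+E_a)=\tau_b(E')+E_a$ is in $K_a$ by $(*)_1$. Let $E_b$ be an idempotent in their intersection.]

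Put $E=E_\infty\in H$. For a finite set $R$ of non-zero letters, let $E_R$ be the sum of the $E_a$, $a\in R$, in increasing order, with $E_\emptyset=E_0$. For a letter $c$ let $c*R=(\{c\}\cup\{a\in R:a>c\})\setminus\{0\}$. By $(*)_2$ we have $E_c+E_R=E_{c*R}$. Define
\[
\bc'(z,R)=\lim_{y\to E_R}\ \lim_{v\to E}\bc(z\vee y,v).
\]
As $\tau_c(E)=E_c$, for any $z,c,R$ the following holds for $E$-almost all $v$:
\begin{enumerate}
\item[$(*)_3$] $\bc(z,v)=\bc'(z,\emptyset)$ and $\bc'(z\vee(v\wedge c),R)=\bc'(z,c*R)$.
\end{enumerate}
At stage $n$, the words $\pi(w)$ with $|w|=n$ are known. Choose $v_n\in H_{\ell_n}$ satisfying $(*)_3$ for each of these finitely many $z$, each $c\in F_n$ and each $R\subseteq F_{n+1}\setminus\{0\}$. Then choose any $\ell_{n+1}$ beyond its support.

Let $w\in T_p$ have length $l$, and let $R_n$ be the set of records of $w\rest[n,l)$. Then $R_n\subseteq F_n$ by $\boxplus$, and $R_n=w(n)*R_{n+1}$. So $\bc'(\pi(w\rest n),R_n)$ does not depend on $n\le l$. Hence $\bc(\pi(w),v_l)=\bc'(\pi(w),\emptyset)=\bc'(0,\rec(w))$.
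\end{proof}

\begin{conclusion}\label{a12}
For every $p$ and finite colouring of $W$ there is a pure extension $q$, with $A_q=A_p$, whose witness sends all legal words containing $\infty$ to words which contain $\infty$ and have one and the same colour. It is obtained by two condensations.
\end{conclusion}

\begin{proof}
Apply \ref{a11}, ignoring the second variable, so that the colour depends only on the set of records. Condense again, letting the non-zero part of each $v_n$ list $F_0\setminus\{0\}$ in increasing order. Let $\pi$ be the second witness, and let $w$ be legal and contain $\infty$. Then $\rec(\pi(w))\subseteq F_0$ by $\boxplus$. Each $a\in F_0\setminus\{0\}$ is a record of $\pi(w)$, as we see by looking at the first $n$ with $w(n)\ge a$.
\end{proof}

\section{Fusion and the preservation of P-points}

For a fusion argument we have to replace one of the conditions $p^u$ by a given extension $r$, while keeping the other words of the same length. Some coordinates have the same history in such a word as in $u$, and by \ref{a4}(a) these must follow $r$. The next claim says that the remaining coordinates can be fitted in between them.

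\begin{claim}[Grafting]\label{b1}
Assume $u\in T_p$, $|u|=n>0$, $p^u\le r$ and $F^r_0=L_p(u)$. Assume that a witness sends the empty word to $v$, and that $v$ is empty or $u$ ends with $\infty$. Then there is $q$ such that:
\begin{enumerate}
\item[(a)] $p\le_{n-1}q$ and $F^q_n=F^p_n$;
\item[(b)] $p^w\le q^w$ for every $w\in T_p$ of length $n$;
\item[(c)] $r\le q^u$.
\end{enumerate}
\end{claim}

\begin{proof}
By \ref{a7}(3) we may assume $F^p_n\subseteq F^r_1$. Let $A=A_p$, $A'=A_r$, and let $c^+$ be as in \ref{a3}(3). Prefixing $u$ to the values of the given witness, we get a witness $\pi$ for $p\le r$. Its numbers satisfy $\ell_i\ge n+i$, and $\pi(\emptyset)=u\cat v$.

\smallskip\noindent\underline{Stage A}: The frame.

Let $F'_i=F^p_i$ for $i\le n$, and for $i\ge1$ let
\[
F'_{n+i}=\{c\in F^r_i:c^+\in F^r_i\cap F^p_{n+i}\}.
\]
Then $(A',\bar F')$ is a frame, and we write $T',L'$ for it. Each $F'_i$ is closed under $c\mapsto c^+$. So by \ref{a3}(2):
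\begin{enumerate}
\item[$(*)_1$] for $w\in T'$ and $j\in A$, the least member $a(w,j)$ of the cell of $j$ is in $A$, and depends only on $j$ and $w^j$.
\end{enumerate}
For $a\in A$ and $i<\omega$, let $a^-$ be the largest member of $F^r_i\cap A$ which is $\le a$, and let
\[
S_i(a)=\{t\in[\ell_i,\ell_{i+1}):b^r_i(a^-)\cap I^p_t\ne\emptyset\}.
\]
By \ref{a6}(2), these are the positions in $[\ell_i,\ell_{i+1})$ at which $a^-$ is active in $\pi(\infty^{i+1})$. Hence:
\begin{enumerate}
\item[$(*)_2$] $S_i(a)$ decreases with $a$. It contains every $t$ such that some $m^r_{i,e}$ is in $I^p_t$, so it is not empty.
\end{enumerate}

Consider $w=w_0\cat w_1\in T'$ with $|w_0|=n$. Let $Y=\{j\in A':w_0^j=u^j\}$. By \ref{a3}(2), a member of $Y$ has the same cell after $w_0$ as after $u$, and this cell is included in $Y$. Get $w^*$ from $w_1$ by replacing each letter $c\notin Y$ with the least member of $L_p(u)$ which is $\ge c$.
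\begin{enumerate}
\item[$(*)_3$] Members of $Y$ have the same history in $w^*$ as in $w_1$. Also $Y\cap L'(w)\subseteq L_r(w^*)$, and $w^*\in T_r$.
\end{enumerate}
[Why? A letter is moved only to the end of its cell after $u$, and that cell is disjoint from $Y$. The inclusion follows, since $Y\cap L'(w_0)\subseteq L_p(u)=F^r_0$ and $F'_{n+i}\subseteq F^r_i$ for $i\ge1$. Applied to initial segments, it shows that the letters of $w^*$ from $Y$ are free when used. The other letters are in $F^r_0$.]

\smallskip\noindent\underline{Stage B}: The witness $\rho$.

On words of length $<n$ let $\rho$ be the identity. Let $\rho(w_0)=w_0\cat(v\wedge w_0(n-1))$. This word is legal for $p$. Indeed, a letter $a<w_0(n-1)$ of $v$ is either in $F^p_n$, and then it is free after $w_0$, or it became free inside $v$, and the truncation does not change its history there. Members of $Y$ have the same history in $\rho(w_0)$ as in $u\cat v$, because they are active at $n-1$ if $v$ is not empty.

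Now let $i<|w_1|$ and $t\in[\ell_i,\ell_{i+1})$. Write $c=w_1(i)$ and $a(j)=a(w\rest(n+i),j)$. Declare $j\in A$ to be active at $t$ when
\[
j\in Y\text{ and }j<\pi(w^*)(t),\qquad\text{or}\qquad j\notin Y,\ j<c\text{ and }t\in S_i(a(j)).
\]
Since $c\in L'(w\rest(n+i))$, we have $j<c$ iff $a(j)<c$.
\begin{enumerate}
\item[$(*)_4$] If $j$ is declared active then $j<c$ and $t\in S_i(a(j))$.
\end{enumerate}
[Why? We may assume $j\in Y$. Then $a(j)\in Y$, it is free after $w^*\rest i$ by $(*)_3$, and it is active at $t$ in $\pi(w^*)$. Apply \ref{a6}(2) to $a(j)$.]
\begin{enumerate}
\item[$(*)_5$] The coordinates declared active form an initial segment of $A$.
\end{enumerate}
[Why? Let $j<j'$ with $j'$ declared active. If $j\notin Y$, use $(*)_4$ and $(*)_2$. If both are in $Y$, this is clear. So let $j\in Y$, $j'\notin Y$, and let $a'$ be the right endpoint of the cell of $j$ after $u$. Then $a'\in L_p(u)\cap L_p(w_0)$ and $a'\le j'$, so $a'\le a(j')$. By $(*)_4$ and $(*)_2$ we have $a'<c\le w^*(i)$ and $t\in S_i(a')$. As $a'\in F^r_0$, \ref{a6}(2) gives $a'<\pi(w^*)(t)$. So $j$ is declared active.]

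Let $\rho(w)(t)$ be the first member of $A$ not declared active, or $\infty$ if there is none. Thus $\rho$ preserves initial segments, and members of $Y\cap A$ have the same history in $\rho(w)$ as in $\pi(w^*)$.
\begin{enumerate}
\item[$(*)_6$] $L'(w)\cap A\subseteq L_p(\rho(w))$.
\end{enumerate}
[Why? Let $j\in L'(w)\cap A$. If $j\in L'(w_0)$ this is clear. If $j\in Y$, use $(*)_3$ and \ref{a5}(1)(d) for $\pi$. In the remaining case, for some $i$ we have $j\in F'_{n+i+1}$ and $j<w_1(i)$. Then $j\in F^p_{n+i+1}$, and by $(*)_2$ it is active in $\rho(w)$ at some position $\ge\ell_i\ge n+i$.]
\begin{enumerate}
\item[$(*)_7$] $\rho(w)\in T_p$.
\end{enumerate}
[Why? Let $i,t$ be as above and $d=\rho(w)(t)\ne\infty$. If $d=a(d)$, then $d$ is free by $(*)_6$ for $w\rest(n+i)$. Otherwise $a(d)$ is declared active, so $d<c$ and $t\in S_i(a(d))$ by $(*)_4$. As $d$ is not declared active, it is in $Y$, and so is its whole cell. Therefore $\pi(w^*)(t)=d$. Hence $d$ is free after $\pi(w^*)\rest t$, and it has the same history in $\rho(w)\rest t$.]

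\smallskip\noindent\underline{Stage C}: The condition.

The frame of $q$ is $(A',\bar F')$. Its first $n$ intervals and their marks are those of $p$, except that the last of these intervals is prolonged up to the beginning of $I^r_0$. After them come the intervals and marks of $r$. For $j\in A$ let $x^q_w(j)=x^p_{\rho(w)}(j)$. For $j\in A'\setminus A$ let $x^q_w(j)=x^r_{w'}(j)$, where $w'$ is the word in $0,\infty$ in which $j$ has history $w_1^j$; if $|w|\le n$, let $w'$ be empty. Note that $x^q_w(j)=x^r_{w^*}(j)$ for every $j\in Y$.

We check \ref{a4}. Whether $j\in Y$ depends only on $w^j$. If $j\in Y$ or $j\notin A$, clauses (a),(b) are inherited from $r$. If $j\in A\setminus Y$, or $j\in A$ and $|w|\le n$, then $\rho(w)^j$ depends only on $j,w^j$ by $(*)_1$. Moreover, a position at which $j$ is inactive yields only such positions. So here (a),(b) are inherited from $p$.

For (c),(d), let $j\in L'(w)$ and consider the set added to $x^q_w(j)$ by a letter above $j$. First let $|w|=n+i$. If $j\in Y$ or $j\notin A$, then $j$ is free after the corresponding word of $r$; so $j\in F^r_i$ and the set is $b^r_i(j)$. If $j\in A\setminus Y$, then by $(*)_6$ the set is $\bigcup\{b^p_t(j):t\in S_i(j)\}$. This contains the marks by $(*)_2$, and it equals $b^r_i(j)$ when $j\in F^r_i$, by \ref{a6}(2). So the set depends only on $i$ and $j$. For $|w|<n$ the set is $b^p_{|w|}(j)$, together with, when $|w|=n-1$, the sets $b^p_{n+t}(j)$ for which $j<v(t)$.

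So $q\in\bbP$, and $\rho$ witnesses $p\le q$. This gives (a). As $\rho(w_0)$ extends $w_0$, it also gives (b). For $w_0=u$ we have $Y=A'$ and $w^*=w_1$, so the identity witnesses (c).
\end{proof}

\begin{claim}[Fusion]\label{b2}
Let $p\in\bbP$, and let $\cO_n\subseteq\bbP$ be open for $n<\omega$.

1) If each $\cO_n$ is dense, then $p$ has a pure extension $q$ such that $A_q$ has a last element and $q^{w\cat\infty}\in\cO_{|w|}$ for every $w\in T_q$.

2) If every condition has a pure extension in each $\cO_n$, then we can get $q^{w\cat c}\in\cO_{|w|}$ for every $w\cat c\in T_q$.

3) $\bbP$ is proper. Hence it preserves cardinals and cofinalities.
\end{claim}

\begin{proof}
1) We choose $p=p_0\le_0p_1\le_1p_2\le_2\cdots$. Given $p_n$, first use \ref{a7}(3) to put a prescribed finite subset of $A_{p_n}$ into $F_{n+1}$. These sets are prescribed so that each member of $A=\bigcup_nA_{p_n}$ is eventually treated.

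Then go through the finitely many legal words $u$ of length $n+1$ ending with $\infty$. If $p'$ is the current condition, choose $r\in\cO_n$ above $(p')^u$. By \ref{a9}(1) and \ref{a7}(2) we may assume $F^r_0=L_{p'}(u)$. Apply \ref{b1}. This does not change $F_0,\dots,F_{n+1}$, and by \ref{b1}(b) it preserves what was achieved for the earlier words. At the end we have $p_{n+1}$ with $p_{n+1}^u\in\cO_n$ for all these $u$.

Define $q'$ with the set of coordinates $A$. Let $F^{q'}_n=F^{p_n}_n$, take the $n$-th interval and its marks from $p_{n+1}$, and let $x^{q'}_w(j)=x^{p_l}_w(j)$ for any $l\ge|w|$ with $j\in A_{p_l}$. Each instance of \ref{a4} for $q'$ is an instance for some $p_l$, so $q'\in\bbP$. Let $\pi_l$ witness $p_l\le_lp_{l+1}$. The word $\pi_n\circ\dots\circ\pi_l(w)$ is the same for all $l\ge\max\{n,|w|\}$, and this defines a witness for $p_n\le_nq'$. So $(q')^{w\cat\infty}\in\cO_{|w|}$ for all legal $w$. Finally get $q$ by adding a last coordinate, as in \ref{a9}(1); the witness $w\mapsto w^+$ preserves lengths and the letter $\infty$.

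2) Do the same for all legal $u$ of length $n+1$, with $r$ a pure extension of $(p')^u$.

3) Let $N$ be a countable elementary submodel of a large enough fragment of $\bV$, with $p,\bbP\in N$. Let $\cO_n$ be the intersection of the first $n+1$ dense open sets in $N$. In the proof of (1) we can choose each $p_n$ in $N$. By \ref{a10}(4), $q$ forces that for infinitely many $n$, some $p_{n+1}^u\in\cO_n\cap N$ is in $G$. So $q$ is $(N,\bbP)$-generic. For the second sentence recall \ref{a9}(3).
\end{proof}

\begin{definition}\label{b3}
A condition $q$ \emph{reads} a name $\dot X$ of a subset of $\bbN$ when $q^w$ decides $\dot X\cap|w|$ for every $w\in T_q$. In this case let $X_w$ be the union, over $l<\omega$, of the values which $q^{w\cat0^l}$ gives to $\dot X\cap(|w|+l)$.
\end{definition}

So $X_{w\cat0}=X_w$, and $q^w\Vdash\dot X\cap|w|=X_w\cap|w|$. Witnesses do not shorten words, so every extension of $q$ reads $\dot X$ too. For a condensation with witness $\pi$, the set attached to $w$ is $X_{\pi(w)}$.

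\begin{claim}\label{b4}
1) Every condition has a pure extension deciding a given sentence.

2) Every condition has an extension which reads a given $\dot X$.
\end{claim}

\begin{proof}
1) By \ref{b2}(1), find a pure extension $q$, with a last coordinate, such that $q^w$ decides the sentence whenever $w$ contains $\infty$. Colour these words by the decision, and apply \ref{a12}. The resulting condition decides the sentence by \ref{a10}(4).

2) By (1), we can apply \ref{b2}(2) with $\cO_n$ the set of conditions deciding $\dot X\cap(n+1)$.
\end{proof}

\begin{claim}\label{b5}
Every P-point $U$ of $\bV$ generates an ultrafilter in $\bV[G]$.
\end{claim}

\begin{proof}
Let $q$ read $\dot X$, and colour $w\in T_q$ by the truth value of $X_w\in U$. Apply \ref{a12} to get $q'$, and replace $q$ by $(q')^{\langle\infty\rangle}$. Passing to the complement of $\dot X$ if necessary, we now have $X_w\in U$ for all $w\in T_q$.

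Choose $B_0\in U$ almost included in every $X_w$. Choose $k_0<k_1<\cdots$ such that $B_0\setminus k_{i+1}\subseteq X_w$ for all $w\in T_q$ of length $k_i+1$. Omitting $k_0$ and renumbering if necessary, we have
\[
B=B_0\cap\bigcup_i[k_{2i+1},k_{2i+2})\in U.
\]
Let $r$ be the condensation of $q$ in which $v_i$ is $\infty$ at $k_{2i}$ and $0$ elsewhere. If $r\in G$, then $q$ has a play $g$ which is $0$ outside $\{k_{2i}:i<\omega\}$. Let $n\in B\cap[k_{2i+1},k_{2i+2})$. The word $w=g\rest k_{2i+2}$ is $g\rest(k_{2i}+1)$ followed by zeros. So $n\in X_w\cap|w|$, and hence $n\in\dot X[G]$. Thus $r\Vdash B\subseteq\dot X$.
\end{proof}

\section{Many characters below $\gd$}

The marks give ultrafilters, one for each kind $e$ and each place $k$ at which we cut the coordinates. The cuts $k<\delta$ fill the character spectrum. The cut $k=\delta$ will give the additional classes in \S4.

\begin{definition}\label{c1}
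Let $k\le\delta$ have uncountable cofinality. Put $x_\delta=\emptyset$; when $\delta$ is used as a letter, it stands for $\infty$. In $\bV[G]$, let $D_{k,e}$ be the filter generated by the co-finite sets and the sets
\[
Y(p,i)=(M^p_e\cap x_i)\setminus x_k\qquad(p\in G,\ i<k).
\]
\end{definition}

\begin{claim}\label{c2}
$D_{k,e}$ is a P-point of character $\cf(k)$, and each of its members almost includes some $Y(p,i)$.
\end{claim}

\begin{proof}
First,
\begin{enumerate}
\item[$(*)_1$] if $p\in G$ and $i<i'\le k$, then $Y(p,i)\setminus x_{i'}$ is infinite.
\end{enumerate}
[Why? The conditions $q$ with $i,i',k\in F^q_0$ are dense above $p$. For such $q$ and large $n$, the condition $q^{0^n\cat i'}$ puts $m^q_{n,e}$ into $x_i$ and keeps it out of $x_{i'}$ and $x_k$.]

By \ref{a10}(3) we have
\begin{enumerate}
\item[$(*)_2$] if $p\le p'\in G$, and $i\le i'<k$ are in $A_{p'}$, then $Y(p',i')\subseteq^*Y(p,i)$.
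\end{enumerate}
So the filter is proper, and each member almost includes some $Y(p,i)$.
\begin{enumerate}
\item[$(*)_3$] $D_{k,e}$ is an ultrafilter.
\end{enumerate}
[Why? Let $q$ read $\dot X$. By \ref{a9}(1) we may assume that $k\in F^q_0$ and that $A_q\cap k$ has a last element $i$. For a word $v$ containing $\infty$, let $m(v)=m^q_{t,e}$, where $t$ is the first position of $\infty$ in $v$. Let $\bc(z,v)$ be the truth value of
\[
m(v)\in X_{z\vee(v\wedge k)}
\]
when this makes sense, and ``false'' otherwise. Apply \ref{a11}, taking $\ell_{n+1}>m(v_n)$. Let $r$ be a condensation by these $v_n$ with $m^r_{n,e}=m(v_n)$. For $w\in T_r$ of length $n$, the condition $r^{w\cat k}$ decides ``$m^r_{n,e}\in\dot X$'' according to $\bc(\pi(w),v_n)$. This value is the same for all $w$ beginning with $\infty$.

Suppose $r^{\langle\infty\rangle}\in G$, and take a play $g$ of $r$ beginning with $\infty$. By \ref{a10}(2), for large $n$ we have $m^r_{n,e}\in Y(r,i)$ iff $g(n)=k$. So $Y(r,i)$ is almost included in $\dot X[G]$ or in its complement.]
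\begin{enumerate}
\item[$(*)_4$] $D_{k,e}$ is a P-point.
\end{enumerate}
[Why? Let $\dot p_n,\dot\imath_n$ be names of members of $G$ and of $k$. Let $\cO_n$ consist of the conditions which, for each $l\le n$, decide $\dot p_l$ and $\dot\imath_l$, extend the former, and have the latter as a coordinate. Above any given condition take $q$ as in \ref{b2}(1). By \ref{a10}(4), it forces $M^q_e\subseteq^*M_e^{\dot p_n}$ and $\dot\imath_n\in A_q$ for all $n$. Extend $q$ to $q'$ by adding a coordinate $i<k$ above $A_q\cap k$. By \ref{a10}(3), $q'$ forces $Y(q',i)\subseteq^*Y(\dot p_n,\dot\imath_n)$ for all $n$.]

There are only $\aleph_1$ sets $M^p_e$, as they belong to $\bV$. By $(*)_2$ it suffices to use $i$ from a cofinal subset of $k$. So the character is at most $\cf(k)$. Given fewer than $\cf(k)$ sets $Y(p,i)$, choose $i'<k$ above all their indices $i$. Then $x_{i'}\in D_{k,e}$, and by $(*)_1$ it almost includes none of them.
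\end{proof}

\begin{claim}\label{c3}
In $\bV[G]$ we have $\gc=\lambda$ and $\gd\ge\kappa$.
\end{claim}

\begin{proof}
The sets $x_j$ are distinct by $(*)_1$ of \ref{c2}. If $q\in G$ reads $\dot X$, then $\dot X[G]=\bigcup\{X_w\cap|w|:q^w\in G\}$. In $\bV$ there are only $\lambda$ pairs $(q,\langle X_w:w\in T_q\rangle)$. So $\gc=\lambda$.

Consider fewer than $\kappa$ names of members of ${}^\omega\omega$. For each such name $\dot h$ and each $n$, fix a maximal antichain deciding $\dot h(n)$. By the $\aleph_2$-c.c.\ and $\cf(\delta)=\kappa$, some $k<\delta$ is above all coordinates of all members of these antichains. We show that, for each $\dot h$, it is forced that $x_k\cap[n,\dot h(n)]=\emptyset$ for infinitely many $n$. Then no $\dot h$ dominates $n\mapsto\min(x_k\setminus n)$.

Let $k\in F^p_0$, and let $n$ be any number above $x^p_\emptyset(k)$. By \ref{b2}(1), $p$ has a pure extension $q$ such that $q^{\langle\infty\rangle}$ extends a member $r$ of the antichain for $\dot h(n)$. The condition $q^{\langle k\rangle}$ has the same intervals and marks as $q^{\langle\infty\rangle}$ and no more free letters. By \ref{a4}(a), it also has the same sets $x_w(j)$ for $j<k$. So the same witness shows $r\le q^{\langle k\rangle}$. Thus $q^{\langle k\rangle}$ decides $\dot h(n)$, and for large $l$ the condition $q^{\langle k\rangle\cat0^l}$ forces $x_k\cap[n,\dot h(n)]=\emptyset$.
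\end{proof}

\section{Consistency of exactly $\bn$ classes}

By CH there is a P-point $U$ in $\bV$. Let $D_0$ be the ultrafilter which it generates in $\bV[G]$, see \ref{b5}; its character is $\aleph_1$. For $1\le e<\bn$ let $D_e=D_{\delta,e}$. We show that $D_0,\dots,D_{\bn-1}$ lie in different classes, and then that they meet every class.

\begin{claim}\label{d1}
No two of $D_0,\dots,D_{\bn-1}$ are nearly coherent, and $D_1,\dots,D_{\bn-1}$ are Q-points.
\end{claim}

\begin{proof}
Let $\dot f$ be a name of a finite-to-one function. Let $\dot h(n)$ be the largest member of any fibre of $\dot f$ which meets $[0,n]$. By \ref{b2}(1), above any condition we can find $q$, with a last coordinate $k$, and a function $h^*\in\bV$, such that $q^{w\cat\infty}\Vdash\dot h(|w|)\le h^*(|w|)$ for all $w\in T_q$. Choose $s_0<s_1<\cdots$ with $s_{l+1}$ above $h^*(s_l)$ and above $I^q_{s_l}$. Then $I^q_{s_l}\subseteq[s_l,s_{l+1})$, and for a play $g$ of $q$:
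\begin{enumerate}
\item[$(*)$] if $g(s_l)=\infty$, then no fibre of $f$ meets both $[0,s_l]$ and $[s_{l+1},\omega)$.
\end{enumerate}

Let $N=2\bn-1$ and $J_n=[s_{Nn},s_{N(n+1)})$. Choose an infinite $C\subseteq\omega$, either the even or the odd numbers, such that $B=\bigcup_{n\notin C}J_n\in U$. Form a condensation $r$ of $q$, with one word for each $n\in C$. This word is $\infty$ at the positions $s_{Nn},\dots,s_{Nn+N-1}$ and $0$ elsewhere. Take its mark of kind $e$ from the position $s_{Nn+2e-1}$.

Suppose $r\in G$, and let $B_e=M^r_e\cap x_k\in D_e$. Let $g$ be the play of $q$ induced by a play of $r$. Consider a large member of $B_e$, coming from the position $s_l$ with $l=Nn+2e-1$. By \ref{a10}(2), the play of $r$ has $\infty$ at the corresponding place, so $g(s_{l-1})=g(s_{l+1})=\infty$. By $(*)$, the fibre of this mark is included in $(s_{l-1},s_{l+2})\subseteq J_n$. So the fibre contains no member of $B$ and no later mark of $r$.

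Hence, after removing finitely many points, $f$ is one-to-one on each $B_e$, and the sets $f[B],f[B_1],\dots,f[B_{\bn-1}]$ are pairwise disjoint.
\end{proof}

For a condition $q$, let $f_q\in\bV$ be the finite-to-one function which is $n$ on $I^q_n$ and $0$ below $I^q_0$. The next claim says that, without touching the coordinates below $k$, we can confine $x_k$ to those old intervals which contain new marks.

\begin{claim}\label{d2}
Let $q\le s$ and $k\in A_q\cap F^q_0\cap F^s_0$. There is $s'\ge q$ such that:
\begin{enumerate}
\item[(a)] $A_{s'}=(A_s\cap k)\cup(A_q\setminus k)$, and $s'$ has the intervals and marks of $s$;
\item[(b)] $x^{s'}_w(j)=x^s_w(j)$ for $j\in A_s\cap k$ and words $w$ in $0,\infty$;
\item[(c)] $s'\Vdash f_q[x_k]\subseteq^*f_q[M^s\cap x_k]$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\pi$, with the numbers $\ell_n$, witness $q\le s$. Call a position $t$ \emph{marked} when $I^q_t$ contains a mark of $s$. Every $[\ell_n,\ell_{n+1})$ contains a marked position. Let $F'_n$ consist of the letters $<k$ of $F^s_n$ and the letters $\ge k$ of $F^q_n$. For $w$ legal in this frame, get $\tilde w$ by changing all letters $>k$ to $\infty$. The histories below $k$ do not change, and $k\in F^s_0$, so $\tilde w\in T_s$.

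Let $\pi'(w)$ begin with $\pi(\emptyset)$, and for $t\in[\ell_n,\ell_{n+1})$, $n<|w|$, let
\[
\pi'(w)(t)=
\begin{cases}
w(n)&\text{if $t$ is marked and $w(n)>k$,}\\
\min\{\pi(\tilde w)(t),k\}&\text{otherwise.}
\end{cases}
\]
In the first case $\pi(\tilde w)(t)>k$, by \ref{a4}(d) and \ref{a6}(2). So coordinates $j<k$ have the same history in $\pi'(w)$ as in $\pi(\tilde w)$. A coordinate $j\ge k$ is active at $t\in[\ell_n,\ell_{n+1})$ iff $t$ is marked and $j<w(n)$.

It follows that $L'(w)\cap A_q\subseteq L_q(\pi'(w))$. Below $k$ this is inherited from $\pi$. From $k$ on it holds by the definition of $\bar F'$, since $\ell_n\ge n$. It also follows that $\pi'(w)$ is legal. A letter $<k$ occurs at the same position of $\pi(\tilde w)$, with the same history; the letter $k$ is in $F^q_0$; and a letter $w(n)>k$ is free by the inclusion just proved.

Let $x^{s'}_w(j)$ be $x^s_{\tilde w}(j)$ for $j<k$ and $x^q_{\pi'(w)}(j)$ for $j\ge k$. By the description of the histories, $s'$ is a condition, $\pi'$ witnesses $q\le s'$, and for $j\ge k$ in $F'_n\cap A_q$,
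\[
b^{s'}_n(j)=\bigcup\{b^q_t(j):t\in[\ell_n,\ell_{n+1})\text{ is marked}\}.
\]
Each of these sets $b^q_t(j)$ contains the marks of $s$ which lie in $I^q_t$. So (c) follows from \ref{a10}(2).
\end{proof}

\begin{claim}\label{d3}
In $\bV[G]$, every ultrafilter is nearly coherent with one of $D_0,\dots,D_{\bn-1}$.
\end{claim}

\begin{proof}
Assume that $p^*$ forces that $\dot D$ is a counterexample.
\begin{enumerate}
\item[$(*)_1$] For every $k<\delta$ there is $q\ge p^*$ with $k\in F^q_0$ such that $q\Vdash f_q[x_k]\in f_q(\dot D)$.
\end{enumerate}
[Why? The function $f(n)=|x_k\cap[0,n]|$ is finite-to-one, so $p^*$ forces $f(\dot D)\ne f(D_0)$. Hence there are $p\ge p^*$ and $B\in U$ such that $p$ forces $f[B]\notin f(\dot D)$. That is, $p$ forces that the union $Z$ of the fibres of $f$ which miss $B$ belongs to $\dot D$. We may assume $k\in F^p_0$.

Condense $p$ to $q$ by words with a single $\infty$, placed so late that each $I^q_n$ contains a member of $B$ below $\min b^q_n(k)$. Let $a<a'$ be large consecutive members of $x_k$. If they lie in different intervals of $q$, then the fibre $[a,a')$ meets $B$. So all but finitely many fibres in $Z$ lie inside one interval of $q$, and this interval meets $x_k$. Thus $q\Vdash f_q[Z]\subseteq^*f_q[x_k]$.]
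\begin{enumerate}
\item[$(*)_2$] For such $k,q$ there are $s\ge q$ and $i\in A_s$ such that $k\in F^s_0$ and $s\Vdash f_q[M^s\cap x_i]\notin f_q(\dot D)$.
\end{enumerate}
[Why? For each $e$, $q$ forces $f_q(\dot D)\ne f_q(D_e)$. So by \ref{c2} it forces that $f_q[M^p_e\cap x_j]\notin f_q(\dot D)$ for some $p\in G$ and $j<\delta$. Let $s$ decide such a pair $(p_e,j_e)$ for each $e$, extend all the $p_e$, and have $k$ and all the $j_e$ in $F^s_0$. Let $i=\max_ej_e$. By \ref{a10}(3), $s$ forces $M^s_e\cap x_i\subseteq^*M^{p_e}_e\cap x_{j_e}$, and there are only finitely many $e$.]

By induction on $\xi<\omega_2$, choose $k_\xi<\delta$ above $\bigcup_{\zeta<\xi}A_{s_\zeta}$, and then $q_\xi,s_\xi,i_\xi$ as in $(*)_1$ and $(*)_2$ for $k_\xi$. This is possible as $\cf(\delta)\ge\aleph_2$. By CH and \ref{a9}(3), there are $\xi<\eta$ such that $f_{q_\xi}=f_{q_\eta}$, call it $f$, and $s_\xi,s_\eta$ are parallel. Let $M$ be their common set of marks.

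Apply \ref{d2} to $q_\eta,s_\eta,k_\eta$ to get $s'$. Since $A_{s_\xi}\subseteq k_\eta$, the conditions $s_\xi$ and $s'$ are parallel as well. By \ref{a9}(2) they have a common extension $r$ with $M^r=M$. As $i_\xi<k_\eta$, by \ref{d2}(c) and \ref{a10}(3) the condition $r$ forces
\[
f[x_{k_\eta}]\subseteq^*f[M\cap x_{k_\eta}]\subseteq^*f[M\cap x_{i_\xi}].
\]
The first set is in $f(\dot D)$ because $r\ge q_\eta$. The last is not, because $r\ge s_\xi$. This is a contradiction.
\end{proof}

We can now collect the results.

\begin{conclusion}\label{d4}
The forcing notion $\bbP$ is as required in the Theorem.
\end{conclusion}

\begin{proof}
By \ref{a9}(3) and \ref{b2}(3), $\bbP$ is proper, satisfies the $\aleph_2$-c.c.\ and has cardinality $\lambda$. Clause (a) is \ref{d1} together with \ref{d3}. For (b), we have $\chi(D_0)=\aleph_1$, and each other $D_e$ is a P-point of character $\cf(\delta)=\kappa$ by \ref{c2} and a Q-point by \ref{d1}.

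For (c), $D_0$ gives $\gu=\aleph_1$, and \ref{c3} gives $\gc=\lambda$ and $\gd\ge\kappa$. The increasing enumerations of the members of a Q-point form a dominating family. The same is then true for any base of it which is closed under finite changes. So $\gd\le\chi(D_1)=\kappa$.

For (d), if $\theta\le\lambda$ is regular and uncountable then $\theta<\delta$, and $D_{\theta,1}$ is a P-point of character $\theta$ by \ref{c2}.
\end{proof}

\begin{conclusion}\label{d5}
If ZFC is consistent, then for every positive integer $n$ it is consistent that there are exactly $n$ near-coherence classes, and so that $\beta[0,\infty)\setminus[0,\infty)$ has exactly $n$ composants.
\end{conclusion}

\begin{proof}
For $n=1$ this is \cite{BsSh}. For $n\ge2$ use \ref{d4}, for example with $\kappa=\lambda=\aleph_2$. The composants correspond bijectively to the classes by \cite{Mio}, \cite{Bl87}.
\end{proof}

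\begin{discussion}\label{d6}
1) In our model every ultrafilter $D$ satisfies exactly one of two alternatives. Either some finite-to-one image of $D$ has character $\aleph_1$, or some finite-to-one image is one of the $\bn-1$ Ramsey ultrafilters $D_e$. So the least character of a finite-to-one image of $D$ is always $\aleph_1$ or $\kappa$, although $\Sp_\chi$ contains all the regular cardinals between them.

2) The construction always gives $\gu=\aleph_1$, and it leaves no gaps among the regular cardinals. It does not decide whether finitely many classes are compatible with $\gu>\aleph_1$, or with prescribed gaps in $\Sp_\chi$ as in \cite{Sh915}.
\end{discussion}

\begin{thebibliography}{99}

\bibitem{BaBl} T. Banakh and A. Blass, \emph{The number of near-coherence classes of ultrafilters is either finite or $2^{\gc}$}, in: Set Theory, Centre de Recerca Matem\`atica Barcelona 2003--2004, Birkh\"auser, 2006, 257--273.

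\bibitem{BBH} V. Bergelson, A. Blass and N. Hindman, \emph{Partition theorems for spaces of variable words}, Proc. London Math. Soc. 68 (1994), 449--476.

\bibitem{Bl86} A. Blass, \emph{Near coherence of filters I: cofinal equivalence of models of arithmetic}, Notre Dame J. Formal Logic 27 (1986), 579--591.

\bibitem{Bl87} A. Blass, \emph{Near coherence of filters II: applications to operator ideals, the Stone--\v Cech remainder of a half-line, order ideals of sequences, and slenderness of groups}, Trans. Amer. Math. Soc. 300 (1987), 557--581.

\bibitem{Bl89} A. Blass, \emph{Applications of superperfect forcing and its relatives}, in: Set Theory and its Applications, Lecture Notes in Math. 1401, Springer, 1989, 18--40.

\bibitem{BsSh} A. Blass and S. Shelah, \emph{There may be simple $P_{\aleph_1}$- and $P_{\aleph_2}$-points and the Rudin--Keisler ordering may be downward directed}, Ann. Pure Appl. Logic 33 (1987), 213--243.

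\bibitem{BrMi} C. Br\"auninger and H. Mildenberger, \emph{A simple $P_{\aleph_1}$-point and a simple $P_{\aleph_2}$-point}, J. Eur. Math. Soc. 25 (2023).

\bibitem{BnSh} J. Brendle and S. Shelah, \emph{Ultrafilters on $\omega$ --- their ideals and their cardinal characteristics}, Trans. Amer. Math. Soc. 351 (1999), 2643--2674.

\bibitem{ChGu} D. Chodounsk\'y and O. Guzm\'an, \emph{There are no P-points in Silver extensions}, Israel J. Math. 232 (2019), 759--773.

\bibitem{Go} W. T. Gowers, \emph{Lipschitz functions on classical spaces}, European J. Combin. 13 (1992), 141--151.

\bibitem{HHO} L. Halbeisen, S. Horvath and T. \"Ozalp, \emph{There may be exactly $n$ $Q$-points}, preprint.

\bibitem{HiSt} N. Hindman and D. Strauss, \emph{Algebra in the Stone--\v Cech Compactification}, de Gruyter, 1998.

\bibitem{HoOz} S. Horvath and T. \"Ozalp, \emph{On the number of $Q$-points}, arXiv:2608.08223.

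\bibitem{Ma} P. Matet, \emph{Some filters of partitions}, J. Symbolic Logic 53 (1988), 540--553.

\bibitem{Mi07} H. Mildenberger, \emph{There may be infinitely many near-coherence classes under $\gu<\gd$}, J. Symbolic Logic 72 (2007), 1228--1238.

\bibitem{Mi24} H. Mildenberger, \emph{Exactly two and exactly three near-coherence classes}, J. Math. Log. 24 (2024).

\bibitem{Mil} A. W. Miller, \emph{Rational perfect set forcing}, in: Axiomatic Set Theory, Contemp. Math. 31, Amer. Math. Soc., 1984, 143--159.

\bibitem{Mio} J. Mioduszewski, \emph{On composants of $\beta R-R$}, in: Proceedings of the Conference Topology and Measure I (Zinnowitz, 1974), Greifswald, 1978.

\bibitem{Sh846} S. Shelah, \emph{The spectrum of characters of ultrafilters on $\omega$}, Colloq. Math. 111 (2008), 213--220.

\bibitem{Sh915} S. Shelah, \emph{The character spectrum of $\beta(\bbN)$}, Topology Appl. 158 (2011), 2535--2555; arXiv:1004.2083.

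\end{thebibliography}

\end{document}
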